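\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[british]{babel}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Area}{Area}

\title[Commensurated abelian subgroups and automaticity]{Commensurated abelian subgroups and CAT(0) groups that are not automatic}
\author{Claude}
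\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F10, 20E06, 20F67}
\keywords{Automatic groups, CAT(0) groups, commensurators, Leary--Minasyan groups}

\begin{document}

\begin{abstract}
Valiunas proved that, in a biautomatic group, the commensurator of a finitely generated abelian subgroup $H$ has finite image in the abstract commensurator of $H$. We obtain the same conclusion from automaticity alone, for groups acting cocompactly on a locally finite tree with stabilisers commensurable to $H$. It follows that a Leary--Minasyan group is automatic if and only if its defining matrix has finite order. The CAT(0) examples with a matrix of infinite order are not even asynchronously automatic. Thus there are CAT(0) groups that are not automatic, and automaticity is not a quasi-isometry invariant. For arbitrary biautomatic groups, we extend Valiunas' theorem from the commensurator to all elements of the group.
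\end{abstract}
\maketitle

\section{Introduction}

A group is automatic if it has a regular language of normal forms such that the paths from the identity to two adjacent vertices of a Cayley graph, run at unit speed, stay uniformly close. It is biautomatic if this remains true when the paths may also start at adjacent vertices, and asynchronously automatic if we return to a common starting point but let the speeds vary. Biautomatic groups are automatic, and automatic groups are asynchronously automatic; the standard reference for all three classes is \cite{epstein}. Much is known about subgroups of biautomatic groups, because their centralisers are described by regular languages \cite{gersten-short}. This tool is not available for the two larger classes.

Whether every CAT(0) group is automatic, or even biautomatic, is an old problem, whose history is recounted in the introduction to \cite{leary-minasyan}. In that paper I.~J.~Leary and A.~Minasyan solved the biautomatic half, using the HNN-extensions
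\[
G(A,L) = \langle \Z^n, t \mid t v t^{-1} = Av \text{ for } v \in L \rangle,
\]
where $A \in GL_n(\Q)$ and $L$ has finite index in $\Z^n \cap A^{-1}(\Z^n)$. By \cite[Theorem~1.1]{leary-minasyan}, the group $G(A,L)$ is CAT(0) exactly when $A$ is conjugate in $GL_n(\R)$ to an orthogonal matrix, and biautomatic exactly when $A$ has finite order. M.~Valiunas \cite{valiunas} then showed that if $A$ has infinite order, no biautomatic group contains $G(A,L)$. S.~Shepherd and Valiunas \cite{shepherd-valiunas} characterised the CAT(0) and the biautomatic groups among generalised Baumslag--Solitar groups of any rank. S.~Hughes and Valiunas found a non-biautomatic lattice in the product of a hyperbolic plane and a tree \cite{hv}, and showed that it is asynchronously automatic \cite{hv-note}. They asked whether every CAT(0) group is asynchronously automatic, and which of the groups $G(A,L)$ are \cite[Questions~1.4(c) and~1.5]{hv-note}.

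These results leave the automatic half of the problem open. We solve it here. We also answer the first question of Hughes and Valiunas, and the second in the CAT(0) case.

\begin{thm} \label{thm:LM}
The group $G(A,L)$ is automatic if and only if $A$ has finite order. If $A$ has infinite order and is conjugate in $GL_n(\R)$ to an orthogonal matrix, then $G(A,L)$ is a CAT(0) group that is not asynchronously automatic.
\end{thm}

For instance, the group
\[
\langle a,b,t \mid [a,b] = 1,\ ta^2b^{-1}t^{-1} = a^2b,\ tab^2t^{-1} = a^{-1}b^2 \rangle,
\]
for which $A$ is the rotation through $\arccos(3/5)$, is not asynchronously automatic. It is quasi-isometric to the biautomatic group $\Z^2 \times F_5$ \cite[Section~1]{leary-minasyan}. Hence neither automaticity nor asynchronous automaticity is invariant under quasi-isometry, even among CAT(0) groups.

Behind Theorem~\ref{thm:LM} is a statement about commensurators. For $H \leq G$, we write $\Comm_G(H)$ for the group of all $g \in G$ such that $H \cap gHg^{-1}$ has finite index in both $H$ and $gHg^{-1}$. Conjugation gives a homomorphism from $\Comm_G(H)$ to the abstract commensurator $\Comm(H)$, which is $GL_n(\Q)$ when $H \cong \Z^n$. The main theorem of \cite{valiunas} says that this homomorphism has finite image if $G$ is biautomatic and $H$ is finitely generated abelian; the case of quasiconvex $H$ is \cite[Theorem~1.2]{leary-minasyan}. For groups acting on trees, we can do without the two-sided hypothesis.

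\begin{thm} \label{thm:main}
Let $G$ act cocompactly on a locally finite tree, and let $H \cong \Z^n$ have finite index in a vertex stabiliser, so that $G = \Comm_G(H)$. Let $\rho\colon G \to \Comm(H) = GL_n(\Q)$ be the conjugation homomorphism. Suppose that either
\begin{enumerate}
\item $G$ is automatic, or
\item $G$ is asynchronously automatic and $\rho(G)$ is bounded in $GL_n(\R)$.
\end{enumerate}
Then $\rho(G)$ is finite.
\end{thm}

Boundedness is needed in (ii), since the Baumslag--Solitar group $BS(1,2)$ is asynchronously automatic \cite[Chapter~7]{epstein}. To deduce Theorem~\ref{thm:LM}, let $G(A,L)$ act on its Bass--Serre tree and take $H = \Z^n$. The image of $\rho$ is $\langle A \rangle$, which gives both negative statements; the positive ones are in \cite[Theorem~1.1]{leary-minasyan}.

Theorem~\ref{thm:main} assumes less about the language than the theorem of \cite{valiunas}, but more about the group. In particular, it does not decide whether $G(A,L)$ can be a subgroup of an automatic group when $A$ has infinite order. Our last result keeps the hypotheses of \cite{valiunas} and strengthens the conclusion: finiteness holds for the partial isomorphisms induced by all elements of $G$, whatever the rank of their domains.

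\begin{thm} \label{thm:fusion}
Let $H$ and $K$ be finitely generated abelian subgroups of a biautomatic group $G$. Then the subgroups
\[
\Gamma_g = \{ (h,ghg^{-1}) \mid h \in H \cap g^{-1}Kg \} \leq H \times K, \qquad g \in G,
\]
fall into finitely many commensurability classes.
\end{thm}

If $K = H$ and $g,g' \in \Comm_G(H)$, then $\Gamma_g$ and $\Gamma_{g'}$ are commensurable exactly when $g$ and $g'$ have the same image in $\Comm(H)$. So Theorem~\ref{thm:fusion} contains \cite[Theorem~1.2]{valiunas}; Example~\ref{ex:fusion} shows what is gained.

The main work is in Theorem~\ref{thm:main}(ii). There $G$ acts geometrically on $\R^n \times T$, where $T$ is the tree. We consider a $k \times k$ square, the product of a segment in $\R^n$ with a segment of $T$ along which $\rho$ runs through the powers of an irrational rotation $A$. As in the usual proof of the quadratic isoperimetric inequality for automatic groups, its boundary is filled by $O(k)$ thin ladders between normal forms. The signed areas of these ladders add up to about $k^2$. On the other hand, after a correction that telescopes, the area of a ladder is made of sums $\sum_j A^j c(e_j)$ along paths $(e_j)$ in a finite graph. We choose the segment of $T$ at random. Uniqueness of normal forms implies that the graph has, up to a polynomial factor, no more paths than $T$ has segments. So only typical paths occur, and for these the sums cancel. Each ladder then has area $O(k^{2/3})$, which is too small.

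Section~\ref{sec:prelim} collects what we need about automata and trees. In Section~\ref{sec:graphs} we describe the shape of normal forms, and in Section~\ref{sec:area} we estimate signed areas. Theorems~\ref{thm:main} and~\ref{thm:fusion} are proved in Sections~\ref{sec:main} and~\ref{sec:fusion} respectively; the latter depends only on Section~\ref{ssec:auto}.

\section{Preliminaries} \label{sec:prelim}

The letters $C$ and $\varepsilon$ denote positive constants that may change from line to line. They, and the constants implied by $O(\cdot)$ and by the word `bounded', depend only on the data fixed at the time. They never depend on the integer $k$ or the track $\gamma$ introduced in Section~\ref{sec:area}.

Directed graphs may have loops and multiple edges, and a \emph{component} of one is a strongly connected component. A \emph{run} of a directed path is a maximal subpath lying in one component. If there are $m$ components, every path consists of at most $m$ runs, separated by single edges.

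\subsection{Automatic structures} \label{ssec:auto}

Let $S$ be a finite alphabet mapping onto a symmetric generating set of a group $G$. We write $d_S$ for the word metric and $|g| = d_S(1,g)$. A word $W \in S^*$ has length $|W|$ and value $\ol{W} \in G$. Its prefix of length $i$ is $W(i)$, with $W(i) = W$ for $i > |W|$. Our automata are finite and deterministic, with partially defined transitions, and each of their states lies on an accepting path.

\begin{defn}
A \emph{normal form} for $G$ is a regular language $\cL \subseteq S^*$ containing exactly one word $W_g$ with value $g$, for each $g \in G$. A \emph{ladder} between words $W$ and $W'$ is a sequence of pairs $(i,i')$, called \emph{rungs}, leading from $(0,0)$ to $(|W|,|W'|)$, in which each step increases exactly one coordinate by $1$. Its \emph{width} is the maximum of $d_S\big(\ol{W(i)},\ol{W'(i')}\big)$ over its rungs. A normal form is an \emph{asynchronous structure} if there is $\kappa \geq 1$ such that, for all $g \in G$ and $s \in S$, there is a ladder of width at most $\kappa$ between $W_g$ and $W_{gs}$.
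\end{defn}

We use the three classes of groups only through the following facts.

\begin{thm} \label{thm:facts}
\leavevmode
\begin{enumerate}
\item Every automatic or asynchronously automatic group has an asynchronous structure \textup{\cite[Theorem~2.5.1 and Sections~7.2--7.3]{epstein}}.
\item Every automatic group is finitely presented and satisfies a quadratic isoperimetric inequality \textup{\cite[Theorem~2.3.12]{epstein}}.
\item Every biautomatic group $G$ has a normal form $\cL$ with the two-sided fellow traveller property \textup{\cite[Theorem~2.5.1]{epstein}}. In particular, for each $g \in G$ the set
\[
\big\{ \ol{W_{ghg^{-1}}(i)}^{\,-1} \, g \, \ol{W_h(i)} \;\big|\; h \in G,\ i \geq 0 \big\}
\]
is finite. If $Z$ is the centraliser of a finite subset of $G$, then $Z$ is finitely generated and $\{ W_h \mid h \in Z \}$ is regular \textup{\cite[Theorem~3.1 and Proposition~4.3]{gersten-short}}. \qed
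\end{enumerate}
\end{thm}

An asynchronous structure passes to any finite-index subgroup by Reidemeister--Schreier rewriting. Indeed, this is done letter by letter by a finite automaton, and it moves each vertex of a path a bounded distance.

We record a ladder as a word over $S \times \{1,2\}$, listing the letters of $W$ and $W'$ in the order in which they are passed. It will be important to have just one ladder for each pair.

\begin{lem} \label{lem:mult}
Let $\cL$ be an asynchronous structure, accepted by an automaton $\fA$, and let $s \in S$. There is an automaton $\fM_s$ whose language consists of exactly one ladder of width at most $\kappa$ between $W_g$ and $W_{gs}$, for each $g \in G$. Moreover, the state $\alpha$ of $\fM_s$ at a rung $(i,i')$ determines the states of $\fA$ reached by $W_g(i)$ and $W_{gs}(i')$, and the element $\delta(\alpha) = \ol{W_g(i)}^{\,-1}\,\ol{W_{gs}(i')}$.
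\end{lem}

\begin{proof}
An automaton that stores two states of $\fA$ and an element of length at most $\kappa$ accepts the set $R$ of all ladders of width at most $\kappa$ between pairs $W_g, W_{gs}$. Eilenberg's cross-section theorem \cite[Section~IX.7]{eilenberg} says that if $f$ is a homomorphism of finitely generated free monoids and $R$ is regular, then some regular $R' \subseteq R$ is mapped by $f$ bijectively onto $f(R)$. Apply it to the homomorphism sending a ladder to its first word. Now take the product of an automaton for $R'$ with the one above, and discard the states that lie on no accepting path.
\end{proof}

\subsection{The affine action} \label{ssec:affine}

Let $G$, $H$ and $\rho$ be as in the first two sentences of Theorem~\ref{thm:main}. Call the tree $T$ and its metric $d$; after subdividing, there are no inversions. From here until the end of Section~\ref{sec:main} we assume that \emph{$\rho(G)$ is torsion-free}, which will be arranged by passing to a subgroup of finite index. Every vertex stabiliser $G_z$ is commensurable to $H \leq \ker\rho$, so $\rho(G_z)$ is finite, and hence trivial. Put $V = H \otimes \R$.

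For the groups $G(A,L)$, the action in the next lemma appears in \cite{leary-minasyan}.

\begin{lem} \label{lem:cocycle}
There is a map $x\colon G \to V$ with $x(gh) = x(g) + \rho(g)x(h)$ for all $g,h \in G$, whose restriction to each vertex stabiliser is a homomorphism with finite kernel onto a lattice in $V$.
\end{lem}

\begin{proof}
For elliptic $u \in G$, choose $m \geq 1$ with $u^m \in H$ and put $v(u) = u^m \otimes \frac1m$. This does not depend on $m$, and $v(gug^{-1}) = \rho(g)v(u)$. A stabiliser $G_z$ is finitely generated and lies in $\ker\rho$, so it has a central subgroup of some finite index $m$ that is contained in $H$. The transfer to this subgroup is $u \mapsto u^m$. Hence $v|_{G_z}$ is a homomorphism; its kernel is finite and its image is a lattice.

In the Bass--Serre presentation of $G$, send each element $u$ of a vertex group to the translation by $v(u)$, and each stable letter $t_e$ to the linear map $\rho(t_e)$. The relations are respected, so $G$ acts affinely on $V$ with linear part $\rho$, and every elliptic $u$ acts as the translation by $v(u)$. Put $x(g) = g \cdot 0$.
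\end{proof}

Note that $x(gug^{-1}) = \rho(g)x(u)$ for elliptic $u$. Fix a Euclidean norm on $V$ and a vertex $o \in T$. For $z = go$ in the orbit $Go$, put $\rho(z) = \rho(g)$ and $\|v\|_z = \|\rho(z)^{-1}v\|$. Then $\|x(g')-x(g)\|_{go} = \|x(g^{-1}g')\|$. As $T$ is locally finite, the norms $\|\cdot\|_z$ and $\|\cdot\|_{z'}$ agree up to a factor bounded in terms of $d(z,z')$.

\begin{lem} \label{lem:coords}
\leavevmode
\begin{enumerate}
\item For $z \in Go$ and $R \geq 1$, at most $CR^n$ elements $g$ satisfy $go = z$ and $\|x(g)\|_z \leq R$.
\item For $v \in V$ and $z \in Go$, there is $\iota(v,z) \in G$ with $\iota(v,z)o = z$ and $\|x(\iota(v,z)) - v\|_z \leq C$.
\item The distance $d_S(\iota(v,z),\iota(v',z'))$ is bounded in terms of $d(z,z')$ and $\|v-v'\|_z$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\rho(z)^{-1}x$ sends the coset $\{g \mid go = z\}$ onto a translate of the lattice $x(G_o)$, with fibres of a fixed finite size. This gives (i) and (ii). For $g = \iota(v,z)^{-1}\iota(v',z')$, both $d(o,go)$ and $\|x(g)\|$ are bounded in terms of the quantities in (iii). By (i) and local finiteness, this leaves finitely many possibilities for $g$.
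\end{proof}

\section{Geometry of normal forms} \label{sec:graphs}

In this section and the next we assume that $\rho(G)$ is bounded, and we choose the norm on $V$ to be $\rho(G)$-invariant. Then $\|\cdot\|_z = \|\cdot\|$ for all $z$, and $x$ is Lipschitz. We also fix an asynchronous structure $\cL$ on $G$, and automata $\fA$ and $\fM_s$ as in Lemma~\ref{lem:mult}.

\begin{defn}
Let $\Sigma$ be a finite directed graph with edges labelled by elements of $G$, and write $\ol{P}$ for the product of the labels along a path $P$. We call $\Sigma$ \emph{faithful} if every path $P$ is determined by its endpoints and $\ol{P}$. A faithful strongly connected graph with at least one edge is \emph{horizontal} if it is a simple cycle whose label is elliptic on $T$, and \emph{vertical} otherwise.
\end{defn}

The automaton $\fA$ is faithful: two paths with the same endpoints and value extend, by a common prefix and suffix, to accepted words with the same value. For the same reason $\fM_s$ is faithful, when an edge reading $(a,1)$ is labelled by $\ol a$ and an edge reading $(a,2)$ by $1$. In a faithful graph, the label of a non-trivial closed path has infinite order.

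\begin{prop} \label{prop:vertical}
If $\Sigma$ is vertical, then $|P| \leq C\big(d(o,\ol{P}o)+1\big)$ for every path $P$ in $\Sigma$.
\end{prop}

\begin{proof}
Call $d(o,\ol{P}o)$ the \emph{displacement} of $P$. We first show that only finitely many paths have displacement below a given bound. This is clear if $\Sigma$ is a simple cycle, since its label is then hyperbolic. Otherwise there are closed paths $B_0$ and $B_1$, based at the same vertex $\alpha$, with different first edges.

Suppose that infinitely many paths have bounded displacement. Extending them at both ends, we get closed paths $P_1,P_2,\ldots$ at $\alpha$ of bounded displacement, with $|P_i| \to \infty$. After passing to a subsequence, they converge to an infinite path $P_\infty$. One of $P_iB_0$ and $P_iB_1$ is not a prefix of $P_\infty$; call it $Q_i$. The position at which $Q_i$ first differs from $P_\infty$ tends to infinity, and we may assume that it is strictly increasing in $i$. Then no $Q_i$ is a prefix of another, so the $Q_i$ freely generate a monoid of closed paths.

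Let $R$ bound the displacements of all the $Q_i$, and let $\nu \geq 2$ bound the valences in $T$. For any $M$ and $m$, the products of $m$ paths taken from $Q_1,\ldots,Q_M$ have $M^m$ distinct labels $g$, by faithfulness. These satisfy $d(o,go) \leq Rm$ and $\|x(g)\| \leq C_M m$, where $C_M \geq 1$ does not depend on $m$. By Lemma~\ref{lem:coords}(i),
\[
M^m \leq \nu^{Rm+1} \cdot C (C_M m)^n .
\]
Letting $m \to \infty$ gives $M \leq \nu^R$ for every $M$, which is absurd.

Now let $\sigma$ bound the displacements of edges, and choose $N$ such that all paths of displacement at most $2\sigma$ have length less than $N$. Given $P$, put $z_m = \ol{P(m)}o$ and $J = [o,\ol{P}o]$. Say that $m$ is \emph{close} if $d(z_m,J) \leq \sigma$; thus $0$ and $|P|$ are close. No vertex occurs more than $N$ times among the $z_m$, so there are $O(d(o,\ol{P}o)+1)$ close times. Suppose that $m$ and $m' > m+1$ are consecutive close times. Each step between them has an endpoint further than $\sigma$ from $J$, and so does not change the nearest-point projection to $J$. Hence $d(z_m,z_{m'}) \leq 2\sigma$ and $m'-m < N$. The bound on $|P|$ follows.
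\end{proof}

In general, the words of an asynchronous structure can be exponentially long. Here they cannot.

\begin{lem} \label{lem:linear}
We have $|W_g| \leq C(|g|+1)$ for all $g \in G$.
\end{lem}

\begin{proof}
Every path $P$ in a component of $\fA$ satisfies $|P| \leq C(|\ol{P}|+1)$. In a vertical component this follows from Proposition~\ref{prop:vertical}. In a horizontal one with label $u$, it holds because $x(u^j) = jx(u)$ and $x(u) \neq 0$. So, if $\fA$ has $m$ components, $W_g$ is a concatenation of at most $2m$ paths satisfying such an inequality. Put
\[
\lambda(g) = \max \Big\{ \sum_{j=1}^{2m} d_S\big(\ol{W_g(i_{j-1})},\ol{W_g(i_j)}\big) \;\Big|\; 0 \leq i_0 \leq \cdots \leq i_{2m} \leq |W_g| \Big\}.
\]
Then $|W_g| \leq C(\lambda(g)+1)$. Moving the $i_j$ across a ladder gives $\lambda(gs) \leq \lambda(g) + 4m\kappa$ for $s \in S$, and so $\lambda(g) \leq \lambda(1) + 4m\kappa|g|$.
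\end{proof}

For a state $\alpha$ in a horizontal component of $\fA$, let $u_\alpha$ be the label of the cycle read from $\alpha$. Let $\mathcal{D}$ be the finite set of lines $\R x(u_\alpha) \subseteq V$. Suppose that $W_g(i)$ leads to such a state $\alpha$ and has value $p$. We then call $i$ a \emph{horizontal position} of $W_g$, and define its \emph{direction} to be the line
\[
\R x(pu_\alpha p^{-1}) = \rho(p)\,\R x(u_\alpha).
\]
The element $pu_\alpha p^{-1}$, and hence the direction, is constant along each horizontal run.

\begin{lem} \label{lem:match}
Let $(i,i')$ be a rung of the ladder between $W_g$ and $W_{gs}$ accepted by $\fM_s$, and let $\alpha$ be the state at this rung. If $\alpha$ lies in a vertical component, then neither $i$ nor $i'$ is a horizontal position. If $\alpha$ lies in a horizontal component, then both are, and their directions agree.
\end{lem}

\begin{proof}
A non-trivial closed path at $\alpha$ spells two words $B$ and $B'$, which label closed paths in $\fA$ at the states reached by $W_g(i)$ and $W_{gs}(i')$. We have $\ol{B'} = \delta(\alpha)^{-1}\ol{B}\,\delta(\alpha)$, and $\ol{B}$ has infinite order, so both words are non-empty. By Proposition~\ref{prop:vertical}, a non-trivial closed path has hyperbolic label in a vertical component, whereas in a horizontal one its label is elliptic. So the three components involved have the same type. If $p$ and $p' = p\delta(\alpha)$ are the values of the two prefixes, then $p\ol{B}p^{-1} = p'\ol{B'}(p')^{-1}$. In the horizontal case, the image of this element under $x$ spans both directions.
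\end{proof}

\section{Signed areas along a random track} \label{sec:area}

Suppose now that some $t \in G$ has $A := \rho(t) \neq 1$. Then $A$ is orthogonal of infinite order, and $t$ is hyperbolic. We take $o$ on the axis of $t$, and put $\tau = d(o,to)$. Let $V_0 \leq V$ be the subspace of vectors with finite $\langle A \rangle$-orbit, let $V_1 = V_0^\perp$, and let $\pi\colon V \to V_1$ be the orthogonal projection. Then $V_1 \neq 0$, the maps $\pi$ and $A$ commute, and no eigenvalue of $A|_{V_1}$ is a root of unity.

\begin{defn}
A \emph{track} is a sequence $\bz = (z_a,\ldots,z_b)$ of at least three vertices of $T$, in which every consecutive triple is a $G$-translate of $(t^{-1}o,o,to)$. Its terms lie in order on the geodesic $[z_a,z_b]$, at intervals of length $\tau$. We parametrise this geodesic linearly by $[a,b]$. The \emph{height} $\eta_\bz(g)$ of $g \in G$ is the parameter of the point of $[z_a,z_b]$ nearest to $go$.
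\end{defn}

Along a track, $\rho(z_{j+1}) = \rho(z_j)A$. Every track can be extended forwards by one term in exactly $q$ ways, where $q = |(G_{t^{-1}o} \cap G_o) \cdot to|$.

For $k \geq 2$, let $\gamma = (y_0,\ldots,y_k)$ be one of the $q^{k-1}$ tracks with $y_0 = o$ and $y_1 = to$. Probabilities refer to the uniform distribution on these tracks. Write $\eta = \eta_\gamma$ and $J = [y_0,y_k]$. Since $T$ is a tree,
\begin{equation} \label{eq:tree}
\text{if $\eta(g) < \eta(g')$, then $[go,g'o]$ contains the part of $J$ parametrised by $[\eta(g),\eta(g')]$.}
\end{equation}
Since $\rho(y_j) = A^j$, we also have
\begin{equation} \label{eq:frame}
\rho(p) = A^j \rho(p^{-1}y_j)^{-1} \qquad \text{for all } p \in G \text{ and } 0 \leq j \leq k.
\end{equation}
The map $\phi = (\pi x,\eta)\colon G \to V_1 \times \R$ is Lipschitz, uniformly in $k$ and $\gamma$.

For $w = (\xi,a)$ and $w' = (\xi',a')$ in $V_1 \times \R$, put $\theta(w,w') = \frac12(a'-a)(\xi+\xi')$. The \emph{signed area} of a closed polygon is
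\[
\Area(w_1,\ldots,w_m) = \theta(w_1,w_2) + \cdots + \theta(w_{m-1},w_m) + \theta(w_m,w_1) \in V_1.
\]
As $\theta$ is antisymmetric, area is additive when polygons are glued along a side. It is invariant under translations, and equivariant under linear maps of $V_1$. It is bounded on polygons of bounded diameter with boundedly many vertices, and it vanishes if all vertices have the same height.

\subsection{Vertical runs}

We begin with a large deviation estimate. Its proof is a standard combination of Parry's Markov chain \cite{parry} with a martingale approximation.

\begin{lem} \label{lem:LD}
Let $\Delta$ be a finite directed graph whose adjacency matrix has spectral radius at most $q$, and let $c$ be a function from its edges to $V_1$. For $1 \leq l \leq k$, at most $Cq^l \exp(-\varepsilon k^{1/3})$ paths $e_1 \cdots e_l$ in $\Delta$ satisfy
\begin{equation} \label{eq:bad}
\Big\| \sum_{j=1}^l A^j c(e_j) \Big\| > k^{2/3}.
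\end{equation}
\end{lem}

\begin{proof}
First consider a component with at least one edge. Let $\lambda \leq q$ be its Perron--Frobenius eigenvalue, with positive right eigenvector $w$. Define a Markov chain on its edges as follows. The first edge is uniformly distributed, and on arrival at a vertex $\alpha$, each edge from $\alpha$ to $\alpha'$ is taken with probability $w(\alpha')/(\lambda w(\alpha))$. Every path of length $l$ has probability at least $C^{-1}q^{-l}$. In particular, there are at most $Cq^l$ such paths.

Let $\Pi$ be the transition operator of this chain. Its eigenvalues have modulus at most $1$, and those of modulus $1$ are roots of unity. Hence $1$ is not an eigenvalue of $\Pi \otimes A|_{V_1}$, and there is a $V_1$-valued function $f$ on edges with $c = f - A\Pi f$. Therefore
\[
\sum_{j=1}^l A^j c(e_j) = Af(e_1) - A^{l+1}(\Pi f)(e_l) + \sum_{j=2}^l A^j\big( f(e_j) - (\Pi f)(e_{j-1}) \big).
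\]
The first two terms are bounded, and the last sum is a martingale with bounded increments. By the Azuma--Hoeffding inequality \cite{azuma}, applied in each coordinate, the left-hand side has norm greater than $R$ with probability at most $C\exp(-\varepsilon R^2/l)$. So this happens for at most $Cq^l\exp(-\varepsilon R^2/l)$ paths in the component.

Now let $\Delta$ have $m$ components. There are $O(k^m)$ ways to choose the edges separating the runs of a path, together with their positions. If \eqref{eq:bad} holds and $k$ is large, then some run contributes a vector of norm greater than $k^{2/3}/(2m)$. Apply the last estimate to that run, using that $A$ is an isometry, and bound the number of choices for every other run, of length $l'$ say, by $Cq^{l'}$. This gives at most $Ck^m q^l \exp(-\varepsilon k^{1/3})$ paths. The factor $k^m$ and the small values of $k$ are absorbed by changing $C$ and $\varepsilon$.
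\end{proof}

Let $\Sigma$ be a vertical graph, and let $\delta$ be any function from its vertices to $G$. Given $p \in G$ and a path $P$ in $\Sigma$ through vertices $\alpha_0,\ldots,\alpha_N$, put $p_m = p\ol{P(m)}$ and $p_m' = p_m\delta(\alpha_m)$, and define
\begin{equation} \label{eq:strip}
\Area_\gamma(p,P) = \sum_{m=1}^N \Area\big( \phi(p_{m-1}),\phi(p_m),\phi(p_m'),\phi(p_{m-1}') \big).
\end{equation}
Each summand is bounded. The next proposition is the key step of the paper.

\begin{prop} \label{prop:cancel}
Fix $\Sigma$, $\delta$ and $M \geq 1$. With probability tending to $1$ as $k \to \infty$, the track $\gamma$ satisfies $\|\Area_\gamma(p,P)\| \leq 2k^{2/3}$ for all pairs $(p,P)$ such that $|p_m| \leq Mk$ for every $m$.
\end{prop}

\begin{proof}
Let $\sigma$ bound $d(o,go)$ whenever $g$ is an edge label or a value of $\delta$. By Proposition~\ref{prop:vertical}, there is a bound $b$ on the lengths of paths $B$ with $d(o,\ol{B}o) \leq \tau+2\sigma$. Fix an integer $r \geq 2$ with $r\tau > (b+2)\sigma$.

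\smallskip
\emph{Step 1: a finite graph of local pictures.} Define a directed graph $\Delta$, independent of $k$ and $\gamma$, as follows. A vertex is a pair $(\alpha,\bz)$, where $\alpha$ is a vertex of $\Sigma$ and $\bz = (z_{-r},\ldots,z_r)$ is a track with $d(o,z_0) \leq \sigma$. There is one edge from $(\alpha,\bz)$ to $(\alpha',\bz')$ for each path $B$ from $\alpha$ to $\alpha'$, possibly trivial, such that
\begin{enumerate}[label=(\alph*)]
\item $\ol{B}z_i' = z_{i+1}$ for $-r \leq i < r$; and
\item $\eta_\bz(\ol{B}) \geq 1$, while $\eta_\bz\big(\ol{B(m)}\big) < 1$ for $0 \leq m < |B|$.
\end{enumerate}
By (a), $d(o,\ol{B}o) \leq \tau+2\sigma$. So $|B| \leq b$, and $\Delta$ is finite. For such an edge $e$, let $c(e) \in V_1$ be the sum \eqref{eq:strip} for the pair $(1,B)$, computed with the map
\[
g \mapsto \big( \pi\rho(z_0)^{-1}x(g),\ \eta_\bz(g) \big)
\]
in place of $\phi$.

\smallskip
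\emph{Step 2: the spectral radius of $\Delta$ is at most $q$.} Consider a path in $\Delta$ with vertices $(\alpha^j,\bz^j)$, for $0 \leq j \leq l$, and edges given by $B_1,\ldots,B_l$. By (a), the formula $w_{j+i} = \ol{B_1 \cdots B_j}\, z^j_i$ defines a track $(w_{-r},\ldots,w_{l+r})$, which we call the \emph{trace} of the path. The path is determined by its first vertex, its trace and the concatenation $B_1 \cdots B_l$. Indeed, (b) tells us where $B_1$ ends, the trace then gives $\bz^1$, and so on.

The trace extends $\bz^0$ by $l$ terms, so there are $q^l$ choices for it. Once it is chosen, the element $g = \ol{B_1 \cdots B_l}$ satisfies $d(go,w_l) \leq \sigma$ and $\|x(g)\| = O(l)$. By Lemma~\ref{lem:coords}(i) there are $O(l^n)$ choices for $g$, and by faithfulness there are $O(l^n)$ choices for $B_1 \cdots B_l$. Hence $\Delta$ has $O(l^nq^l)$ paths of length $l$, as required.

\smallskip
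\emph{Step 3: encoding.} Reversing the edges of $\Sigma$ and inverting their labels gives another vertical graph, and running through the $p_m$ backwards changes the sign of \eqref{eq:strip}. By applying what follows to both graphs, we may restrict attention to pairs with $\eta(p_0) \leq \eta(p_N)$. We may also assume that $p_0o$ and $p_No$ lie within $2\sigma$ of $J$. Indeed, by \eqref{eq:tree}, a summand vanishes unless both $p_{m-1}o$ and $p_mo$ do, so we can delete the vanishing summands at both ends before choosing the orientation.

By Proposition~\ref{prop:vertical}, whenever $p_mo$ and $p_{m'}o$ are within $2\sigma$ of $J$ we have
\begin{equation} \label{eq:times}
|m-m'| \leq C\big( |\eta(p_m)-\eta(p_{m'})| + 1 \big).
\end{equation}
Put $j_0 = \lfloor \eta(p_0) \rfloor + r$ and $j_1 = \lfloor \eta(p_N) \rfloor - r$. If $j_1 \leq j_0$, then $N$ is bounded, and so is the area. Otherwise $r \leq j_0 < j_1 \leq k-r$. For $j_0 \leq j \leq j_1$, let $m_j$ be the least $m$ with $\eta(p_m) \geq j$. Then $m_j \geq 1$, and $d(p_{m_j}o,y_j) \leq \sigma$ by \eqref{eq:tree}. By \eqref{eq:times}, the parts of $P$ before $m_{j_0}$ and after $m_{j_1}$ have bounded length.

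Put $\bz^j = p_{m_j}^{-1}(y_{j-r},\ldots,y_{j+r})$, indexed from $-r$ to $r$. Then $(\alpha_{m_j},\bz^j)$ is a vertex of $\Delta$, and $\eta_{\bz^j}(g)$ is the truncation of $\eta(p_{m_j}g)-j$ to $[-r,r]$. It follows that, for $j < j_1$, the part of $P$ between $m_j$ and $m_{j+1}$ defines an edge $e_j$ from $(\alpha_{m_j},\bz^j)$ to $(\alpha_{m_{j+1}},\bz^{j+1})$. If $p_{m_j}g$ is one of the points $p_m$, $p_m'$ in this part, then $d(p_{m_j}go,y_j) \leq (b+2)\sigma < r\tau$, so no truncation takes place. Using \eqref{eq:frame}, we get
\[
\phi(p_{m_j}g) = \big(\pi x(p_{m_j}),\, j\big) + \big( A^j \pi\rho(z^j_0)^{-1}x(g),\ \eta_{\bz^j}(g) \big).
\]
So this part of $P$ contributes exactly $A^jc(e_j)$, and
\[
\Area_\gamma(p,P) = \sum_{j=j_0}^{j_1-1} A^jc(e_j) + O(1).
\]

\smallskip
\emph{Step 4: a union bound.} Suppose that $k$ is large and $\|\Area_\gamma(p,P)\| > 2k^{2/3}$. By Step~3, the following exist: integers $j_0 \geq r$ and $l \geq 1$ with $j_0+l+r \leq k$; an element $g$ with $|g| \leq Mk$ and $d(go,y_{j_0}) \leq \sigma$; and a path of length $l$ in $\Delta$ that satisfies \eqref{eq:bad} and has trace $g^{-1}(y_{j_0-r},\ldots,y_{j_0+l+r})$.

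Fix $j_0$ and $l$, and condition on $y_0,\ldots,y_{j_0+r}$. There are $O(k^n)$ choices for $g$, by Lemma~\ref{lem:coords}(i), and at most $Cq^l\exp(-\varepsilon k^{1/3})$ choices for the path, by Step~2 and Lemma~\ref{lem:LD}. Each choice prescribes the next $l$ terms of $\gamma$, an event of conditional probability at most $q^{-l}$. Summing over $j_0$ and $l$, the probability of failure is $O\big(k^{n+2}\exp(-\varepsilon k^{1/3})\big)$, which tends to $0$.
\end{proof}

\subsection{Horizontal runs}

There is no cancellation along a horizontal run of a ladder, as its two sides may travel a long way at different heights. However, since $A$ turns their direction, such runs cannot drift far along $J$ as we pass from one normal form to the next.

For a line $\ell \subseteq V$ not contained in $V_0$, let $X_\ell$ be the undirected graph with vertex set $\{ p \in G \mid \rho(p)^{-1}\ell \in \mathcal{D} \}$, in which $p$ and $p'$ are adjacent if $d_S(p,p') \leq \kappa$.

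\begin{lem} \label{lem:pinned}
On each connected component of $X_\ell$, the values of $\eta$ lie in an interval of length at most $C$, where $C$ does not depend on $\ell$, $k$ or $\gamma$.
\end{lem}

\begin{proof}
Suppose that $\eta$ is not constant on the component. Then each of its values there is taken at a vertex $p$ that has a neighbour of a different height. By \eqref{eq:tree}, $d(po,y_j)$ is bounded, where $j = \lfloor \eta(p) \rfloor$. By \eqref{eq:frame}, the line
\[
A^{-j}\ell = \rho(p^{-1}y_j)^{-1}\rho(p)^{-1}\ell
\]
then belongs to a finite set $\mathcal{D}'$ independent of $\ell$, $k$ and $\gamma$.

A line preserved by $A^m$ is fixed pointwise by $A^{2m}$, so it lies in $V_0$ if $m \neq 0$. Hence, for any two lines $\ell_1,\ell_2 \in \mathcal{D}'$ not contained in $V_0$, there is at most one $m \in \Z$ with $A^m\ell_1 = \ell_2$. This leaves finitely many possibilities for the difference of two values of $j$ as above.
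\end{proof}

For $g \in G$ and $0 \leq i \leq |W_g|$, write $p = \ol{W_g(i)}$ and define an \emph{adjusted height} $\eta_g(i)$ as follows.
\begin{itemize}
\item If $i$ is not a horizontal position, then $\eta_g(i) = \eta(p)$.
\item If $i$ is horizontal with direction $\ell \not\subseteq V_0$, then $\eta_g(i)$ is the minimum of $\eta$ on the connected component of $X_\ell$ containing $p$.
\item If $i$ is horizontal with direction $\ell \subseteq V_0$, then $\eta_g(i)$ is the height of the first point of the run containing $i$.
\end{itemize}
The function $\eta_g$ is constant on each horizontal run of $W_g$. Moreover, $\eta_g(i) = \eta(p) + O(1)$: in the second case by Lemma~\ref{lem:pinned}, and in the third because a horizontal run stays in a subset of $T$ of bounded diameter. Put $\phi_g(i) = (\pi x(p),\eta_g(i))$.

A step of the accepted ladder between $W_g$ and $W_{gs}$, from a rung $(i,i')$ to a rung $(j,j')$, is given the \emph{adjusted area}
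\[
\Area\big( \phi_g(i),\phi_g(j),\phi_{gs}(j'),\phi_{gs}(i') \big).
\]
This is bounded. The adjusted area of a sequence of steps is the sum of their adjusted areas.

\begin{lem} \label{lem:horizontal}
The run of an accepted ladder in a horizontal component of $\fM_s$ has bounded adjusted area.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:match}, the two sides of the run lie in horizontal runs of $W_g$ and $W_{gs}$ with a common direction $\ell$. So they have constant adjusted heights $a$ and $a'$, and $a'-a$ is bounded. Let $\xi_0,\xi_0'$ and $\xi_1,\xi_1'$ be the values of $\pi x$ at the ends of the first and last rungs. The interior rungs cancel, and $\theta$ vanishes along the sides, so the adjusted area is
\[
\tfrac12(a'-a)\big( (\xi_1-\xi_0) + (\xi_1'-\xi_0') \big).
\]
If $\ell \not\subseteq V_0$, then the two ends of a rung lie in the same connected component of $X_\ell$, and $a = a'$. If $\ell \subseteq V_0$, then on either side a full turn of the cycle in $\fA$ changes $x$ by a vector of $\ell \subseteq \ker\pi$. Hence $\xi_1-\xi_0$ and $\xi_1'-\xi_0'$ are bounded.
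\end{proof}

\section{The proof of Theorem~\ref{thm:main}} \label{sec:main}

We first show that unbounded $\rho(G)$ is excluded by the Dehn function. This is a corridor argument of the kind used by M.~R.~Bridson for abelian-by-free groups \cite{bridson}.

\begin{prop} \label{prop:bounded}
In the setting of Section~\ref{ssec:affine}, if $G$ satisfies a quadratic isoperimetric inequality then $\rho(G)$ is bounded.
\end{prop}

\begin{proof}
We may assume that $\rho$ is non-trivial. Choose $t \in G$ with $A = \rho(t) \neq 1$, and with $|\det A| < 1$ if this is possible. Take $o$ on the axis of $t$, and put $\tau = d(o,to)$. We claim that for distinct $z,z' \in Go$, and $u,v \in V$ with $\|u\|_z \leq 1$ and $\|v\|_{z'} \leq 1$,
\begin{equation} \label{eq:corridor}
\sum_{y \in Y} \min\{ \|u\|_y,\|v\|_y \} \leq C\, d(z,z'), \qquad \text{where } Y = Go \cap (z,z'].
\end{equation}

Put $k = d(z,z')$. For $y \in Y$, let $\chi_y(g)$ be $1$ if $y \in [z,go]$ and $0$ otherwise, and let $f_y(w) = \min\{\|w-ku\|_y,\|w-kv\|_y\}$ for $w \in V$. Define an antisymmetric function on $G \times G$ by
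\[
\omega(g,g') = \tfrac12\sum_{y \in Y} \big( \chi_y(g')-\chi_y(g) \big)\big( f_y(x(g)) + f_y(x(g')) \big).
\]
The sum of $\omega$ around a closed sequence of bounded length and diameter in $G$ is bounded, uniformly in $z,z',u,v$. Indeed, $\chi_y$ is constant on the sequence unless $y$ is one of the boundedly many vertices near its image in $T$, and for those $y$ the function $f_y \circ x$ has bounded oscillation on it. By the isoperimetric inequality, the sum of $\omega$ around any closed sequence of $O(k)$ points with bounded gaps is therefore $O(k^2)$.

By Lemma~\ref{lem:coords}(iii), there is such a sequence through the images under $\iota$ of
\[
(0,z),\ (0,z'),\ (kv,z'),\ (kv,z),\ (ku+kv,z),\ (ku+kv,z'),\ (ku,z'),\ (ku,z),
\]
in this cyclic order. On four of its sides the first coordinate moves in steps $\pm u$ or $\pm v$ and the second is fixed; there $\omega$ vanishes. On the other four the first coordinate has a fixed value $w$, and the second moves through points of $Go$ boundedly close to the successive vertices of $[z,z']$. Along such a side each $\chi_y$ changes boundedly many times, always at points where $f_y \circ x = f_y(w) + O(1)$. So the side contributes $\pm\sum_y f_y(w) + O(k)$, and the total is
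\[
\sum_{y \in Y} \big( f_y(0) - f_y(kv) + f_y(ku+kv) - f_y(ku) \big) + O(k) = 2k\sum_{y \in Y} \min\{\|u\|_y,\|v\|_y\} + O(k).
\]
This proves \eqref{eq:corridor}.

Suppose that $|\det A| < 1$. The lattice $x(G_{to}) = Ax(G_o)$ has smaller covolume than $x(G_o)$, so there is $h \in G_{to} \setminus G_o$. For $m \geq 1$, the element $h_m = t^mht^{-m} \in \ker\rho$ fixes $t^{m+1}o$ but not $t^mo$. Hence $[o,h_mo]$ passes through $t^mo$ and has length at most $2(m+1)\tau$. Taking $u = v$ in \eqref{eq:corridor} gives $\|A^{-m}\| = O(m)$, which is impossible as $|\det A^{-m}|$ grows exponentially. By the choice of $t$, it follows that $|\det A| = 1$.

Next apply \eqref{eq:corridor} to $[o,t^mo]$, let $u$ and $A^{-m}v$ range independently over an orthonormal basis, and add the results. We obtain
\[
\sum_{j=1}^m \min\{ \|A^{-j}\|,\|A^{m-j}\| \} = O(m).
\]
Since $|\det A| = 1$, the Jordan form shows that either $\|A^j\| \to \infty$ as $j \to \pm\infty$, or $\beta = \sup_{j \in \Z}\|A^j\|$ is finite. The last estimate rules out the first alternative.

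Finally, let $g \in G$, and choose $u$ with $\|u\|_{go} = 1$ and $\|u\| = \|\rho(g)\|$. Apply \eqref{eq:corridor} with $z = go$, $z' = t^mgo$ and $v = A^mu$. The set $Y$ contains $m$ vertices of the form $t^jo$, and at each of these both $u$ and $v$ have norm at least $\|\rho(g)\|/\beta$. Thus
\[
m\|\rho(g)\|/\beta \leq C\big(m\tau + 2d(o,go)\big).
\]
Letting $m \to \infty$ gives $\|\rho(g)\| \leq C\beta\tau$, a bound independent of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:facts}, $G$ has an asynchronous structure, and in case (i) it also satisfies a quadratic isoperimetric inequality. Both properties pass to subgroups of finite index. By Selberg's lemma, we may therefore replace $G$ with the preimage of a torsion-free finite-index subgroup of $\rho(G)$. Now $\rho(G)$ is bounded, either by hypothesis or by Proposition~\ref{prop:bounded}. Suppose for a contradiction that it is non-trivial, so that Sections~\ref{sec:graphs} and~\ref{sec:area} apply.

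Fix a unit vector $u \in V_1$, and let $\gamma = (y_0,\ldots,y_k)$ be a track with $y_0 = o$ and $y_1 = to$. Let $(i,j)$ run anticlockwise through the integer points on the boundary of the square $[0,k]^2$, and consider the elements $\iota(iu,y_j)$. By Lemma~\ref{lem:coords}, consecutive ones are a bounded distance apart, and $\phi(\iota(iu,y_j)) = (iu+O(1),\,j)$. The polygon formed by these points has area $k^2u+O(k)$. Joining consecutive elements by geodesics in the Cayley graph changes the area by $O(1)$ each time. We obtain an edge loop $g_0,g_1,\ldots,g_N = g_0$ with $N = O(k)$, $|g_m| = O(k)$ and
\begin{equation} \label{eq:square}
\sum_{m=1}^N \theta\big(\phi(g_{m-1}),\phi(g_m)\big) = k^2u + O(k).
\end{equation}

By Lemma~\ref{lem:linear}, there is $M \geq 1$, independent of $k$ and $\gamma$, such that $|W_{g_m}| \leq Mk$ for all $m$. For each large $k$, choose $\gamma$ so that the conclusion of Proposition~\ref{prop:cancel} holds, with this $M$, for each of the finitely many vertical components of the automata $\fM_s$. Here $\delta$ is the function given by Lemma~\ref{lem:mult}.

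Let $g$ and $gs$ be consecutive vertices of the loop, and consider the accepted ladder between $W_g$ and $W_{gs}$. It consists of boundedly many runs, separated by single steps. The single steps have bounded adjusted area, and so do the horizontal runs, by Lemma~\ref{lem:horizontal}. On a vertical run no height is adjusted, by Lemma~\ref{lem:match}; so its adjusted area is a sum \eqref{eq:strip}, and has norm at most $2k^{2/3}$. Hence the whole ladder has adjusted area $O(k^{2/3})$.

For $g \in G$, let $I(g)$ be the sum of $\theta$ along the sequence
\[
\phi(1),\ \phi_g(0),\ \phi_g(1),\ \ldots,\ \phi_g(|W_g|),\ \phi(g).
\]
Then $I(g) + \theta(\phi(g),\phi(gs)) - I(gs)$ is the adjusted area of the ladder plus the areas of two bounded polygons, one at each end. It follows that
\[
\theta\big(\phi(g_{m-1}),\phi(g_m)\big) = I(g_m) - I(g_{m-1}) + O(k^{2/3}) \qquad \text{for } 1 \leq m \leq N.
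\]
When we sum over $m$, the terms involving $I$ cancel. By \eqref{eq:square} we get $k^2u = O(k^{5/3})$, which is false for large $k$.
\end{proof}

\section{The proof of Theorem~\ref{thm:fusion}} \label{sec:fusion}

We use the finitely many velocities of loops in an automaton for an abelian subgroup. Their directions go back to W.~D.~Neumann and M.~Shapiro \cite{neumann-shapiro} and underlie \cite{leary-minasyan}. The normalisation by word length and the passage to the double centraliser are taken from \cite{valiunas}. What we add is that the graph of every partial conjugation is spanned by pairs of velocities.

\begin{proof}[Proof of Theorem~\ref{thm:fusion}]
Let $\cL$ be as in Theorem~\ref{thm:facts}(iii). The centraliser $C_G(H)$ is finitely generated, so $C_G(C_G(H))$ is the centraliser of a finite set; it is abelian and contains $H$. The same holds for $K$. Intersecting with $H \times K$ preserves commensurability, so we may replace $H$ and $K$ by these larger groups. Thus $\{W_h \mid h \in H\}$ and $\{W_h \mid h \in K\}$ are accepted by automata $\fA_H$ and $\fA_K$.

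Let $B$ label a non-trivial closed path at a state $\alpha$ of $\fA_H$. Choose words $U$ leading to $\alpha$, and $Y$ leading from $\alpha$ to an accept state. Then
\[
a = \ol{U}\,\ol{B}\,\ol{U}^{\,-1} = \ol{UBY}\;\ol{UY}^{\,-1} \in H.
\]
A different choice of $U$ multiplies $\ol{U}$ on the left by an element of $H$, so it does not change $a$. If $B'$ labels another non-trivial closed path at $\alpha$, then $\ol{B}$ and $\ol{B'}$ commute. So the accepted words $UBB'Y$ and $UB'BY$ have the same value, whence $BB' = B'B$ and $B^{|B'|} = (B')^{|B|}$. It follows that the \emph{velocity} $a \otimes \frac{1}{|B|} \in H \otimes \Q$ depends only on $\alpha$. Let $D_H$ be the finite set of velocities, and define $D_K$ in the same way.

Fix $g \in G$. Let $E \leq (H \times K) \otimes \Q$ be the span of $\Gamma_g$, and let $E'$ be the span of $E \cap (D_H \times D_K)$. We claim that $E = E'$. This proves the theorem, since $D_H \times D_K$ has finitely many subsets, and subgroups of $H \times K$ with the same span are commensurable.

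Let $(h,h') \in \Gamma_g$ have $|W_h|$ minimal among the elements of $\Gamma_g$ with the same image in $E/E'$. For each $i \leq \min\{|W_h|,|W_{h'}|\}$, record the states reached by $W_h(i)$ in $\fA_H$ and by $W_{h'}(i)$ in $\fA_K$, together with the element $\ol{W_{h'}(i)}^{\,-1}g\,\ol{W_h(i)}$. By Theorem~\ref{thm:facts}(iii), the number of possible records is at most some $N_g$ depending only on $g$.

Suppose that a record is repeated. Then $W_h = UBY$ and $W_{h'} = U'B'Y'$, where $B$ and $B'$ label closed paths of the same positive length, and
\[
\ol{U'}^{\,-1}g\,\ol{U} = \ol{U'B'}^{\,-1}g\,\ol{UB}.
\]
Put $a = \ol{U}\,\ol{B}\,\ol{U}^{\,-1} \in H$ and $a' = \ol{U'}\,\ol{B'}\,\ol{U'}^{\,-1} \in K$. The last equation says that $gag^{-1} = a'$, so $(a,a') \in \Gamma_g$. As $|B| = |B'|$, the vector $(a,a') \otimes \frac{1}{|B|}$ lies in $D_H \times D_K$, and hence in $E'$. Therefore $(a^{-1}h,(a')^{-1}h') \in \Gamma_g$ has the same image in $E/E'$ as $(h,h')$. But $W_{a^{-1}h} = UY$ is shorter than $W_h$, a contradiction.

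Thus $\min\{|W_h|,|W_{h'}|\} < N_g$. Each of $h$ and $h'$ determines the other, so there are only finitely many such pairs. The image of $\Gamma_g$ in the rational vector space $E/E'$ is then a finite subgroup, hence trivial, and $E = E'$.
\end{proof}

\begin{ex} \label{ex:fusion}
Let $\Lambda = \langle a,b,t_1,t_2,\ldots \mid [a,b] = 1,\ [t_i,ab^i] = 1 \text{ for } i \geq 1 \rangle$, and let $H = \langle a,b \rangle$. By Britton's lemma, $H \cap t_i^{-1}Ht_i = \langle ab^i \rangle$. These subgroups are pairwise incommensurable, so by Theorem~\ref{thm:fusion} no biautomatic group contains $\Lambda$. Commensurators of subgroups of $H$ do not detect this. Indeed, $H$ is an abelian retract of $\Lambda$, so $\Comm_\Lambda(H')$ has trivial image in $\Comm(H')$ for every $H' \leq H$.
\end{ex}

\end{document}
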